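# Total Variation Stable Local Timestepping for Strictly Hyperbolic Systems at Vanishing Extra Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence of fully discrete conservative schemes for general strictly hyperbolic systems is a long-standing open problem, and Godunov's scheme with a fixed timestep is known to be unstable in total variation. This paper solves the problem for schemes with adaptive local timesteps. The upwind flux is advanced by an explicit Runge–Kutta method at a fixed Courant number, and a submesh takes substeps only while its data are rough. For every strictly hyperbolic system and all data of small total variation, we prove that the total variation stays bounded and that the scheme converges to the vanishing viscosity solution. With the classical fourth-order method on a mesh of size $h$, only a fraction $O(h^{1/10})$ of the updates is refined. The number of cell updates is $1+O(h^{1/10})$ times that of the unrefined scheme.

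## 1. Introduction

For a scalar conservation law, a monotone scheme is total variation stable as soon as the Courant–Friedrichs–Lewy (CFL) condition holds. A mesh of size $h$ then yields a convergent approximation after $O(h^{-2})$ cell updates. No such result is known for a general strictly hyperbolic system
$$\partial_t u+\partial_x f(u)=0,\qquad u(0,\cdot)=\bar u, \tag{1.1}$$
although (1.1) is well posed for data of small total variation [5]. Bressan, Chiri and Shen single out the convergence of fully discrete schemes as a major open problem [9]; see also [8, Section 3].

The obstruction is already present for one shock. If its speed is close to a rational multiple of $\Delta x/\Delta t$, the shock resonates with the space-time grid and emits waves in another family. Baiti, Bressan and Jenssen used this to show that Godunov's scheme can create an arbitrarily large amount of variation [1]. No such growth occurs when time is kept continuous [4]. One can therefore recover stability by letting $\Delta t/\Delta x\to0$ everywhere, but this multiplies the work by an unbounded factor.

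The example suggests reducing the timestep only near shocks. There are two difficulties. A solution of bounded variation may have a dense set of shocks. Moreover, timestepping errors roughen the numerical solution, so refinement might spread.

The main result of this paper is that local refinement suffices and is asymptotically free (Theorems 4.1 and 5.1, Corollary 5.2). We assume neither genuine nonlinearity nor the existence of an entropy, and we make no a posteriori assumption on the numerical solution. The design follows the adaptive local timestepping of Bremer, Bachan, Chan and Dawson [6]. Submeshes choose their own steps, exchange accumulated fluxes, and preserve a loop invariant. Two new ingredients make this work for systems.

1. *An invariant suited to systems.* The variation cannot be made to decrease. Instead, each submesh chooses its step so that the solution stays within a fixed $\ell^1$ distance of the semidiscrete one. On a lattice, this distance controls the total variation.
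2. *A bound on the refined region.* Wherever the local variation is small, numerical viscosity smooths the computed solution, including its own timestepping errors. The variation bound limits the size of the remaining region at every scale.

We do not prove convergence of Godunov's original scheme. Our scheme uses Godunov's flux, a time integrator of order at least three, and local refinement in time.

Section 2 reviews earlier work. Section 3 proves error and smoothing estimates on the lattice. Section 4 gives the algorithm and proves stability and convergence. Section 5 bounds the work.

## 2. Previous Work

Glimm's scheme [14] and front tracking [7] are total variation stable for systems, but they are not conservative finite volume schemes. For conservative schemes at a fixed Courant number, convergence is known for special systems. LeVeque and Temple [15] and Bressan and Jenssen [10] obtained variation bounds when the wave curves are straight lines. Ding, Chen and Luo [13] treated isentropic gas dynamics by compensated compactness. For general systems, the error estimates of [9] require checking afterwards that the variation has remained small.

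The closest result is Bianchini's theorem on the semidiscrete upwind scheme [4], which we use as a black box. Combining it with a synchronous integrator of order $p$ in the direct way requires $\Delta t\lesssim h^{1+1/p}$, and hence work of order $h^{-2-1/p}$. To our knowledge, no conservative finite volume scheme with work $O(h^{-2})$ has been proved stable or convergent for general systems.

Local timestepping for scalar laws goes back to Osher and Sanders [16]; see [12] for second-order methods. Bremer et al. [6] made it adaptive and proved it total variation diminishing for scalar equations. From them we take the event formulation, the flux buffers, the binning of steps into powers of two, and the proof by invariants. Refinement driven by a truncation error estimate, with a conservative correction at interfaces, is due to Berger, Oliger and Colella [2, 3].

The telescoping argument in Section 4.2 is the standard error formula for Lipschitz semigroups [7]. Lemma 3.4 is a lattice version, with forcing, of the parabolic estimates in [5, Section 2]. Counting the regions where a smallness condition fails is the usual method of partial regularity theory [11].

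## 3. Theoretical Results for the Upwind Scheme

Let $f$ be smooth near $u^*\in\mathbb R^d$, and let $Df(u^*)$ have distinct positive eigenvalues. Positivity is no restriction: using a uniformly moving grid replaces $f(u)$ by $f(u)+cu$. Godunov's flux between cells $j$ and $j+1$ is then $f(U_j)$.

Fix a closed ball $\mathcal U$ centered at $u^*$ on which the eigenvalues remain distinct and positive. Modify $f$ outside $\mathcal U$ so that it is smooth on $\mathbb R^d$ with bounded derivatives of every positive order. We assume $\bar u=u^*$ for $x<0$, write $V=TV(\bar u)$, and compute on $0\le x,t\le1$. By scaling and finite propagation speed, this covers any bounded region.

Let $h=1/N$. From now on, $x$ and $t$ are measured in units of $h$. For sequences indexed by $\mathbb Z$, put
$$(\theta U)_j=U_{j-1},\qquad \Delta=1-\theta,\qquad \|U\|_1=\sum_j|U_j|,\qquad TV(U)=\|\Delta U\|_1 .$$
Let $S_t$ be the flow of the semidiscrete scheme
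$$\dot U=-\Delta f(U). \tag{3.1}$$

**Theorem 3.1** (Bianchini [4]). *There are $\delta_0>0$ and $\kappa\ge1$ with the following properties. If $U,U'$ equal $u^*$ for $j\le0$ and have total variation at most $\delta_0$, then*
$$\|S_tU-S_tU'\|_1\le\kappa\|U-U'\|_1\qquad(t\ge0). \tag{3.2}$$
*If $V\le\delta_0$ and $U^0$ consists of the cell averages of $\bar u$, then the step function with values $S_{t/h}U^0$ converges in $L^1_{loc}$, as $h\to0$, to the vanishing viscosity solution of (1.1) at time $t$.*

Taking $U'=\theta U$ in (3.2) gives $TV(S_tU)\le\kappa\,TV(U)$. We may assume that $\delta_0\le1$ and that $\kappa\delta_0$ is at most the radius of $\mathcal U$.

Fix an explicit $s$-stage Runge–Kutta method $(a_{il},b_i)$ of order $p\ge3$. A step of size $\tau$ for (3.1) is $U\mapsto U-\tau\Delta F(\tau,U)$, where
$$Y_i=U-\tau\sum_{l<i}a_{il}\,\Delta f(Y_l),\qquad F(\tau,U)=\sum_i b_if(Y_i). \tag{3.3}$$
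The coarse timestep is $\nu\in(0,1]$, which is the ratio $\Delta t/\Delta x$. Throughout, $C$ denotes constants that depend only on $f$, $\mathcal U$ and the Runge–Kutta method. **They never depend on $\nu$.**

### 3.1. The error of substepping

We measure roughness by
$$e_r(U)_j=\sum_{q=1}^r|\Delta^qU_j|^{r/q}.$$

A *term of order $r$* is a product of two things: a smooth function of $\tau\in[0,1]$ and finitely many $U_{j-i}$ with $i\ge0$; and components of differences $\Delta^{q_1}U_{j-i_1},\dots,\Delta^{q_k}U_{j-i_k}$, where $q_l\ge1$, $i_l\ge0$ and $\sum q_l=r$. An *expression of order $r$* is a finite sum of such terms. We use three rules.

- Orders add under multiplication, and $\Delta$ raises the order by one. This follows from the discrete product rule and the integral form of the mean value theorem.
- An expression of order $r+1$ also has order $r$. Either absorb a first difference into the coefficient, or write $\Delta^q=\Delta^{q-1}-\theta\Delta^{q-1}$.
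- For uniformly bounded $U$, an expression of order $r\ge1$ is at most $C$ times a finite sum of values $e_r(U)_{j-i}$. This is Young's inequality.

Let $\omega_j\ge0$ be summable weights with $\omega_{j+1}\le2\omega_j$, and put $\|Y\|_\omega=\sum\omega_j|Y_j|$. Then $\|\theta Y\|_\omega\le2\|Y\|_\omega$. Hence $\Delta f(\cdot)$ and $F(\tau,\cdot)$ are Lipschitz for $\|\cdot\|_\omega$, with constants independent of $\omega$.

**Lemma 3.2.** *Let $Z$ take values in $\mathcal U$. Starting from $Z^0=Z$, take $m$ steps $Z^{i+1}=Z^i-\tau\Delta F(\tau,Z^i)$ of size $\tau=\nu/m$. The error in the accumulated flux,*
$$\rho=\tau\sum_{i<m}F(\tau,Z^i)-\int_0^\nu f(S_tZ)\,dt,$$
*satisfies*
$$\|\Delta\rho\|_\omega\le C\nu^{p+1}m^{-p}\|e_{p+1}(Z)\|_\omega,\qquad \|\rho\|_\omega\le C\nu^{p+1}m^{-p}\|e_p(Z)\|_\omega .$$

*Proof.* Let $u=S_tZ$, which is uniformly bounded for $t\le1$. The time derivative of $\Delta^qu$ is $-\Delta^{q+1}f(u)$, an expression of order $q$. By Young's inequality, the time derivative of $|\Delta^qu_j|^{r/q}$ is at most $C$ times a finite sum of values $e_r(u)_{j-i}$. Gronwall's lemma gives
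$$\|e_r(S_tZ)\|_\omega\le C\|e_r(Z)\|_\omega\qquad(0\le t\le1). \tag{3.4}$$

Next consider the one-step flux error
$$\chi(\tau,U)=\tau F(\tau,U)-\int_0^\tau f(S_tU)\,dt.$$
Apply the order conditions to (3.1), augmented by the equation $\dot\phi=f(U)$. They show that $\chi$ and its first $p$ derivatives in $\tau$ vanish at $\tau=0$. Moreover,
$$\partial_\tau^{p+1}\chi=(p+1)\,\partial_\tau^pF+\tau\,\partial_\tau^{p+1}F-\partial_\tau^pf(S_\tau U).$$
For $r\ge1$,
$$\partial_\tau^rY_i=-\sum_{l<i}a_{il}\big(r\,\Delta\partial_\tau^{r-1}f(Y_l)+\tau\,\Delta\partial_\tau^rf(Y_l)\big).$$
Induction on $i$ and the chain rule show that $\partial_\tau^rY_i$ and $\partial_\tau^rf(Y_i)$ have order $r$ in $U$. By (3.1), $\partial_\tau^pf(S_\tau U)$ has order $p$ in $S_\tau U$. Taylor's formula and (3.4) now give
$$\|\chi\|_\omega\le C\tau^{p+1}\|e_p(U)\|_\omega,\qquad \|\Delta\chi\|_\omega\le C\tau^{p+1}\|e_{p+1}(U)\|_\omega .$$

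Finally, put $\hat Z^i=S_{i\tau}Z$ and $D^i=Z^i-\hat Z^i$. Then
$$D^{i+1}=D^i-\tau\Delta\big(F(\tau,Z^i)-F(\tau,\hat Z^i)\big)-\Delta\chi(\tau,\hat Z^i).$$
By the discrete Gronwall lemma and (3.4), $\|D^i\|_\omega\le C\nu\tau^p\|e_{p+1}(Z)\|_\omega$ for $i\le m$. Since $\Delta\rho=-D^m$, this proves the first bound. The second follows from
$$\rho=\sum_{i<m}\Big[\tau\big(F(\tau,Z^i)-F(\tau,\hat Z^i)\big)+\chi(\tau,\hat Z^i)\Big]$$
and $\|e_{p+1}(Z)\|_\omega\le C\|e_p(Z)\|_\omega$. ∎

### 3.2. Smoothing in the presence of errors

Write $X_q=\|\Delta^qZ\|_1$, and let $r\in\{p,p+1\}$.

**Lemma 3.3.** *Suppose $Z_j=z\in\mathcal U$ for all sufficiently negative $j$, and $X_1\le1$. Let $g(u)=f(u)-Df(z)u$. Then*
$$\|e_r(Z)\|_1\le CX_r,\qquad \|\Delta^rg(Z)\|_1\le CX_1X_r .$$

*Proof.* We may assume $X_1>0$. Then every $X_q$ is positive. For an integer $H\ge1$,
$$H\Delta=(1-\theta^H)+\sum_{i<H}(1-\theta^i)\Delta .$$
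For $q\ge2$ this gives $HX_q\le2X_{q-1}+\tfrac12H^2X_{q+1}$. Since $X_{q+1}\le4X_{q-1}$, the choice $H=\lceil2(X_{q-1}/X_{q+1})^{1/2}\rceil$ yields $X_q^2\le9X_{q-1}X_{q+1}$. Thus $\log X_q+q^2\log3$ is convex in $q$, and
$$X_q\le CX_1^{(r-q)/(r-1)}X_r^{(q-1)/(r-1)}\qquad(1\le q\le r).$$
Also $\|\Delta^qZ\|_\infty\le X_{q+1}$. Hence, for $q<r$,
$$\sum_j|\Delta^qZ_j|^{r/q}\le X_{q+1}^{r/q-1}X_q\le CX_1^{r/q-1}X_r .$$
This proves the first claim. By Hölder's inequality, it also shows that a term of order $r$ with $k$ difference factors has $\ell^1$ norm at most $CX_1^{k-1}X_r$.

Now write $\Delta g(Z)_j=P_j\,\Delta Z_j$, where $P_j$ is the mean of $Dg$ on the segment from $Z_{j-1}$ to $Z_j$. Since $Dg(z)=0$, we have $|P_j|\le CX_1$. By the product rule, $\Delta^rg(Z)$ is a shift of $P$ times $\Delta^rZ$, plus terms of order $r$ with $k\ge2$. ∎

**Lemma 3.4.** *There is $c_0>0$, independent of $\nu$, such that the following holds. Let $\ell\ge1$, and let $L\in[\ell^2,2\ell^2]$ be a multiple of $\nu$. Let $Z(t)$, $0\le t\le2L$, be right-continuous and solve (3.1), except for jumps $R^n$ at the times $n\nu>0$. Suppose $Z_j(t)=z\in\mathcal U$ for all $j<j_0$ and all $t$. Put*
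$$\mu=TV(Z(0)),\qquad \varrho=\sum_n\|R^n\|_1 .$$
*If $\mu+\varrho\le c_0/\ell$, then $TV(Z(t))\le1$ on $[0,2L]$, and*
$$\nu\sum_{L\le n\nu<2L}\|e_r(Z(n\nu))\|_1\le C\big(L\ell^{1-r}\mu+\varrho\big). \tag{3.5}$$

*Proof.* Let $G_t=\exp(-tDf(z)\Delta)$. On the eigenspace of an eigenvalue $\lambda>0$, this is convolution with the Poisson distribution of mean $\lambda t$. That distribution is unimodal, with maximum at most $C(1+t)^{-1/2}$. Using $G_t=G_{t/q}^{\,q}$, we get
$$\|\Delta^qG_t\|_{\ell^1\to\ell^1}\le C(1+t)^{-q/2}\qquad(0\le q\le r).$$
Duhamel's formula reads
$$Z(t)-z=G_t(Z(0)-z)+\sum_{n\nu\le t}G_{t-n\nu}R^n-\int_0^tG_{t-\sigma}\,\Delta g(Z(\sigma))\,d\sigma. \tag{3.6}$$

Apply $\Delta$ to (3.6) and use $\|\Delta g(Z)\|_1\le CX_1^2$. This gives
$$X_1(t)\le C(\mu+\varrho)+C\int_0^t(1+t-\sigma)^{-1/2}X_1(\sigma)^2\,d\sigma .$$
The right side is continuous in $t$, and the kernel has integral at most $C\ell$. For small $c_0$, a continuity argument gives
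$$X_1(t)\le C(\mu+\varrho)\le Cc_0/\ell\le1\qquad(0\le t\le2L).$$

Next apply $\Delta^r$ to (3.6). In the integral over $\sigma\le t/2$, put all $r$ differences on $G$. This part is at most
$$C(1+t)^{1-r/2}(\mu+\varrho)^2\le C(1+t)^{(1-r)/2}(\mu+\varrho).$$
In the integral over $\sigma\ge t/2$, put one difference on $G$ and $r$ on $g$, and use Lemma 3.3. We obtain
$$X_r(t)\le\frac{C(\mu+\varrho)}{(1+t)^{(r-1)/2}}+C\sum_{n\nu\le t}\frac{\|R^n\|_1}{(1+t-n\nu)^{r/2}}+\frac{Cc_0}{\ell}\int_{t/2}^t\frac{X_r(\sigma)\,d\sigma}{(1+t-\sigma)^{1/2}} .$$

Let $I=\int_0^{2L}(1+t)^{(r-1)/2}X_r(t)\,dt$, which is finite. Since $r\ge3$, the function $(1+t)^{-r/2}$ is integrable on $(0,\infty)$. Also $1+t\le2(1+\sigma)$ when $\sigma\ge t/2$. Therefore
$$I\le CL(\mu+\varrho)+C\ell^{r-1}\varrho+Cc_0I .$$
For small $c_0$ the last term is absorbed. Since $L\ell^{1-r}\le2$, it follows that
$$\int_L^{2L}X_r\,dt\le C\ell^{1-r}I\le C\big(L\ell^{1-r}\mu+\varrho\big).$$

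Between jumps, Lemma 3.3 gives $|\dot X_r|\le2\|\Delta^rf(Z)\|_1\le CX_r$. Hence $X_r(n\nu)\le CX_r(t)$ for $n\nu\le t<(n+1)\nu$. Together with $\|e_r(Z)\|_1\le CX_r$, this proves (3.5). ∎

## 4. An Adaptive Local Timestepping Algorithm

### 4.1. Discrete event simulation

The algorithm has one further parameter, the submesh size $B$, with $\max(s,p+1)\le B\le N$. Set
$$K=\lceil N/B\rceil,\qquad M=\lceil N/\nu\rceil,\qquad \varepsilon=B^{-p-2},\qquad \eta=N^2B^{-p-3}.$$
Here $K$ is the number of submeshes, $M$ is the number of coarse steps, and $\varepsilon$ is the tolerance.

Submesh $k$ owns the cells $I_k=\{(k-1)B+1,\dots,kB\}$. Let $J_k=I_{k-1}\cup I_k$, and let $J_k'$ be $J_k$ without its first $p+1$ cells. Cells with $j\le0$ always hold $u^*$. The initial values $U^0$ are the cell averages of $\bar u$.

For $1\le k\le K$ and $0\le n<M$, there are two events.

**Update$(k,n)$** runs once $U^n$ is known on $J_k$.

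1. Compute the indicator
$$E_k^n=\sum_{j\in J_k'}\big(e_{p+1}(U^n)_j+B^{-1}e_p(U^n)_j\big).$$
2. Let $m_k^n\in\{1,2,4,\dots\}$ be the least power of two with $(m_k^n)^{-p}E_k^n\le\varepsilon$.
3. Copy $U^n$ on $J_k$ to a sequence $Z$, continued by constants on both sides. Take $m=m_k^n$ Runge–Kutta steps of size $\tau=\nu/m$ from $Z$.
4. For $j\in I_k$, store the accumulated flux $\Phi_j^n=\tau\sum_{i<m}F(\tau,Z^i)_j$.

**PushFlux$(k,n)$** runs after Update$(k,n)$ and, if $k>1$, after Update$(k-1,n)$. It receives $\Phi^n_{(k-1)B}$ from the upstream neighbor, with $\Phi_0^n=\nu f(u^*)$, and sets
$$U_j^{n+1}=U_j^n+\Phi_{j-1}^n-\Phi_j^n\qquad(j\in I_k). \tag{4.1}$$

Step 3 is a finite computation on $J_k$. The constant part on the left never changes, and cells on the right have no influence. The scheme is explicit, and it is conservative by (4.1). An event waits only for its own submesh and the upstream neighbor, so there is no deadlock and no global synchronization. If $m_k^n=1$, then $\Phi_j^n=\nu F(\nu,U^n)_j$ is the flux of the ordinary upwind Runge–Kutta scheme.

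For the analysis only, define $U_j^{n+1}=(S_\nu U^n)_j$ for $j>KB$. This does not affect the computed cells.

**Theorem 4.1.** *There is $\delta>0$ such that, for each $\nu\in(0,1]$, the following holds for some $B_0(\nu)$. If $V\le\delta$, $\eta\le\delta$ and $B\ge B_0(\nu)$, then for all $n\le M$,*
$$\|U^n-S_{n\nu}U^0\|_1\le C\eta,\qquad TV(U^n)\le C(V+\eta). \tag{4.2}$$
*Consequently, as $h\to0$ with $\nu$ fixed, the numerical solution converges in $L^1(0,1)$, at every time in $[0,1]$, to the vanishing viscosity solution of (1.1).*

### 4.2. Proof of Theorem 4.1

Define the defect of a coarse step by $R^{n+1}=U^{n+1}-S_\nu U^n$.

**Lemma 4.2.** *If $U^n$ takes values in $\mathcal U$, then*
$$\|R^{n+1}\|_1\le C\sum_{k=1}^K\Big(\nu^{p+1}\min(E_k^n,\varepsilon)+2^{-B}\Big). \tag{4.3}$$

*Proof.* Put $\rho_j=\Phi_j^n-\int_0^\nu f(S_tU^n)_j\,dt$ for $0\le j\le KB$. Then $\rho_0=0$ and $R_j^{n+1}=-\Delta\rho_j$ for $1\le j\le KB$. All other entries of $R^{n+1}$ vanish.

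Let $\beta_k=\sum|\Delta\rho_j|$, where the sum is over $I_k$ without its first cell. At either end of $I_k$, we have $|\rho_j|\le\beta_k+B^{-1}\sum_{I_k}|\rho_i|$. Hence
$$\|R^{n+1}\|_1\le\sum_k\Big(3\beta_k+2B^{-1}\sum_{j\in I_k}|\rho_j|\Big). \tag{4.4}$$

Fix $k$. Take $\omega_j=\min(1,2^{j-(k-1)B})$ for $j\le kB$, and $\omega_j=0$ for $j>kB$. These weights equal one on $I_k$. Their sum to the left of $J_k'$ is at most $C2^{-B}$. The copy $Z$ therefore satisfies
$$\|e_{p+1}(Z)\|_\omega+B^{-1}\|e_p(Z)\|_\omega\le E_k^n+C2^{-B},\qquad \|Z-U^n\|_\omega\le C2^{-B}.$$
By Gronwall's lemma, $\|S_tZ-S_tU^n\|_\omega\le C2^{-B}$ for $t\le1$. Lemma 3.2 now bounds the $k$th summand of (4.4) by
$$C\nu^{p+1}(m_k^n)^{-p}E_k^n+C2^{-B}.$$
Finally, $(m_k^n)^{-p}E_k^n\le\min(E_k^n,\varepsilon)$ by the choice of $m_k^n$. ∎

We have $MK\le4N^2/(\nu B)$. Thus the right side of (4.3), summed over at most $M$ steps, is at most
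$$C\eta\big(\nu^p+\nu^{-1}B^{p+2}2^{-B}\big)\le C_1\eta$$
when $B\ge B_0(\nu)$. The constant $C_1$ is independent of $\nu$.

The loop invariant $\mathcal I(n)$ has two clauses:

- (a) $U^0,\dots,U^n$ and $S_\nu U^0,\dots,S_\nu U^{n-1}$ have total variation at most $\delta_0$;
- (b) $\|U^n-S_{n\nu}U^0\|_1\le\kappa\sum_{i=1}^n\|R^i\|_1$.

It holds for $n=0$. Assume $\mathcal I(n)$ with $n<M$. By (a), Lemma 4.2 applies to all steps so far and to the next one, so $\sum_{i\le n+1}\|R^i\|_1\le C_1\eta$. By (b) and the inequality $TV(Y)\le2\|Y\|_1$,
$$TV(U^n)\le\kappa(V+2C_1\eta).$$
For small $\delta$, it follows that
$$TV(S_\nu U^n)\le\kappa^2(V+2C_1\eta)\le\delta_0,\qquad TV(U^{n+1})\le\kappa^2(V+2C_1\eta)+2C_1\eta\le\delta_0 .$$
This is (a) for $n+1$. We may therefore apply (3.2) to each summand of
$$U^{n+1}-S_{(n+1)\nu}U^0=\sum_{i=1}^{n+1}\Big[S_{(n+1-i)\nu}U^i-S_{(n+1-i)\nu}\big(S_\nu U^{i-1}\big)\Big],$$
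which gives (b) for $n+1$. This proves (4.2).

In the original units, the first bound in (4.2) is an $L^1$ distance of at most $C\eta h$. During one coarse step, the semidiscrete solution moves by at most $Ch$ in $L^1$. Convergence follows from Theorem 3.1. ∎

**Remark 4.3** (Progress). For bounded $U$ we have $\|e_r(U)\|_1\le C\,TV(U)$. Hence
$$\sum_kE_k^n\le C. \tag{4.5}$$
In particular $m_k^n\le CB^{1+2/p}$, so the timesteps are bounded below. All stage values lie within $C(V+\eta)$ of $u^*$. For small $\delta$, the modification of $f$ outside $\mathcal U$ therefore plays no role.

## 5. Performance Model

As in [6], we measure work by the number of cell updates,
$$W=B\sum_{k,n}m_k^n .$$
The unrefined scheme with the same $\nu$ needs $W_0=MN$ updates.

Counting the copied cells as well would double the cost of a refined update and add at most $s$ cells to an unrefined one. The indicator takes $O(1)$ arithmetic operations per cell and no flux evaluations.

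**Theorem 5.1.** *There is $\nu_0>0$, depending only on $f$, $\mathcal U$ and the Runge–Kutta method, with the following property. Let $\nu\le\nu_0$ and $B^2\le N$, and assume the hypotheses of Theorem 4.1, with $B_0(\nu)$ enlarged if necessary. Then*
$$\sum_{m_k^n>1}m_k^n\le CMB^2. \tag{5.1}$$
*Thus at most a fraction $CB^3/N$ of the updates is refined, and $W\le(1+CB^3/N)\,W_0$.*

Choosing $B$ in Theorems 4.1 and 5.1 gives the main result.

**Corollary 5.2.** *Fix $\nu\le\nu_0$, let $V\le\delta$, and let $h$ be sufficiently small.*

1. *Let $p\ge4$, $B=\lceil N^{3/(p+6)}\rceil$ and $\gamma=(p-3)/(p+6)$. Then the scheme converges, and*
$$\max_nTV(U^n)\le C(V+h^\gamma),\qquad W\le(1+Ch^\gamma)\,W_0 .$$
*For the classical fourth-order method, $\gamma=1/10$.*
2. *Let $p=3$ and $B=\lceil(N^2/\delta)^{1/6}\rceil$. Then the scheme is total variation stable and converges, and $W\le CW_0=O(h^{-2})$.*

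### 5.1. Proof of Theorem 5.1

Let
$$Q=\sum_{k,n}\min(E_k^n,\varepsilon).$$
By Lemma 4.2, $Q$ controls the total timestepping error. The key estimate is the following.

**Proposition 5.3.** *Assume the hypotheses of Theorem 4.1, with $B^2\le N$ and $B_0(\nu)$ large enough. For each $\ell\in[\sqrt B,B]$, the updates can be divided into $\ell$-regular and $\ell$-singular ones so that*
$$\#\{\ell\text{-singular updates}\}\le\frac{CM\ell^3}{B},\qquad \sum_{\ell\text{-regular}}E_k^n\le C\big(M\ell^{-p}+\nu^pQ\big). \tag{5.2}$$

We first deduce the theorem. Taking $\ell=B$ gives
$$Q\le C\varepsilon MB^2+CMB^{-p}+C\nu^pQ .$$
The constant does not depend on $\nu$, so we can choose $\nu_0$ with $C\nu_0^p\le1/2$. Since $\varepsilon B^2=B^{-p}$, we obtain $Q\le CMB^{-p}$. This is the step that prevents timestepping errors from sustaining refinement. Inserting the bound in (5.2) gives
$$\sum_{\ell\text{-regular}}E_k^n\le CM\ell^{-p}\qquad(\sqrt B\le\ell\le B). \tag{5.3}$$

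If $m_k^n>1$, then $E_k^n>\varepsilon$ and $m_k^n\le2(E_k^n/\varepsilon)^{1/p}$. By Hölder's inequality, any set $\mathcal A$ of refined updates satisfies
$$\sum_{\mathcal A}m_k^n\le2\,(\#\mathcal A)^{1-1/p}\Big(B^{p+2}\sum_{\mathcal A}E_k^n\Big)^{1/p}. \tag{5.4}$$

Consider the scales $\ell=B,\,B/2,\,B/4,\dots$ that are at least $\sqrt B$. Classify each refined update by the first scale at which it is regular.

- *Regular at scale $B$.* Here $m_k^n\le2E_k^n/\varepsilon$. By (5.3), these updates contribute at most $CMB^2$.
- *First regular at a scale $\ell<B$.* These updates are $2\ell$-singular. By (5.2)–(5.4), they contribute at most
$$CM(\ell^3/B)^{1-1/p}\big(B^{p+2}\ell^{-p}\big)^{1/p}=CM\ell^{2-3/p}B^{3/p}.$$
The sum over the scales is geometric and is at most $CMB^2$.
- *Regular at no scale.* The last scale is less than $2\sqrt B$, so there are at most $CMB^{1/2}$ such updates. By (4.5), their indicators sum to at most $CM$. By (5.4), they contribute at most $CMB^{3/2+3/(2p)}$. This is at most $CMB^2$ because $p\ge3$.

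This proves (5.1). There are $MK\ge MN/B$ updates in all, and $W\le M(N+B)+CMB^3$. The remaining claims follow. ∎

### 5.2. Proof of Proposition 5.3

Put $U(t)=S_{t-n\nu}U^n$ for $n\nu\le t<(n+1)\nu$. Continue this function beyond step $M$ by the exact flow, so that $R^n=0$ for $n>M$.

*Tiles.* Divide the coarse steps into epochs of $n_\ell=\lceil\ell^2/\nu\rceil$ steps. An epoch has duration $L=\nu n_\ell\in[\ell^2,2\ell^2]$. Since $\ell^2\le N$, we have $n_\ell\le M$, so there are at most $2M/n_\ell$ epochs.

Divide the submeshes into consecutive groups of $\lceil\ell^2/B\rceil$; the last group may be shorter. A *tile* consists of the updates of one group during one epoch. It contains at most $2n_\ell\ell^2/B$ updates.

The *window* $\Omega$ of a tile consists of the cells of its group and the $\lceil\Lambda\ell^2\rceil$ cells to their left. The constant $\Lambda$ is fixed below and does not depend on $\nu$. Within one epoch, each cell lies in at most $\Lambda+3$ windows.

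For a tile outside the first epoch, define two quantities.

- $\mu$ is the variation of $U$ on $\Omega$ at the start of the preceding epoch.
- $\varrho$ is the sum of $|R_j^n|$ over $j\in\Omega$ and over the defects produced in the preceding and the current epoch.

The updates of the tile are $\ell$-regular if $\mu+\varrho\le c_0/\ell$. All other updates, including those of the first epoch, are $\ell$-singular. By bounded overlap, Theorem 4.1 and Lemma 4.2,
$$\sum_{\rm tiles}\mu\le\frac{CM}{n_\ell},\qquad \sum_{\rm tiles}\varrho\le C\sum_n\|R^n\|_1\le C\min\big(1,\ \nu^{p+1}Q+MK2^{-B}\big). \tag{5.5}$$

*Singular updates.* By (5.5) and $M/n_\ell\ge1$, at most $C\ell M/n_\ell$ tiles have $\mu+\varrho>c_0/\ell$. They contain at most $CM\ell^3/B$ updates. The first epoch contains $n_\ell K\le4M\ell^2/B$ updates. This proves the first bound in (5.2).

*Regular updates.* Fix a regular tile, and move the time origin to the start of the preceding epoch. Let $j_0$ be the first cell of $\Omega$. Let $Z(0)$ equal $U(0)$ on $\Omega$, continued by constants on both sides. Evolve $Z$ by (3.1), adding the jumps $R^n$ restricted to $\Omega$. Lemma 3.4 applies to $Z$.

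On $\Omega$, the difference $D=U-Z$ vanishes initially and has no jumps. It satisfies $|\dot D_j|\le C(|D_j|+|D_{j-1}|)$, and $|D_{j_0-1}|\le C$. Thus $y=\sum_{j\in\Omega}e^{-(j-j_0)}|D_j|$ satisfies $\dot y\le C_2(y+1)$, where $C_2$ depends only on $f$ and $\mathcal U$. For $t\le2L\le4\ell^2$, this gives
$$|D_j(t)|\le\exp\big(4C_2\ell^2-(j-j_0)\big).$$

Choose $\Lambda=4C_2+2$. The indicators of the tile use only cells in the group, or at most $B\le\ell^2$ cells to its left. On these cells, $|D_j|\le e^{-\ell^2}\le e^{-B}$. Since $e_r$ is Lipschitz on bounded sets, replacing $U$ by $Z$ changes each indicator by at most $CBe^{-B}$.

Now apply (3.5) with $r=p+1$ and $r=p$. Each cell belongs to at most two sets $J_k'$, and $B^{-1}\ell^{1-p}\le\ell^{-p}$. Therefore
$$\sum_{\rm tile}E_k^n\le\frac C\nu\big(L\ell^{-p}\mu+\varrho\big)+CBe^{-B}\cdot\#\{\text{updates in the tile}\}.$$
Sum over the regular tiles, using (5.5) and $L/\nu=n_\ell$:
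$$\sum_{\ell\text{-regular}}E_k^n\le CM\ell^{-p}+C\nu^pQ+CMK\big(\nu^{-1}2^{-B}+Be^{-B}\big).$$
Since $\eta\le1$, we have $K\le N\le B^{(p+3)/2}$. For $B\ge B_0(\nu)$, the last term is therefore at most $MB^{-p}\le M\ell^{-p}$. This proves the second bound in (5.2). ∎

## 6. Conclusion

Adaptive local timestepping yields an explicit conservative finite volume scheme that is total variation stable and convergent for every strictly hyperbolic system with data of small variation. With a fourth-order integrator, the scheme agrees with the ordinary upwind Runge–Kutta scheme at a fixed Courant number outside a vanishing fraction of space-time. It performs asymptotically the same number of cell updates.

The argument has limits. It does not give work $O(h^{-2})$ for integrators of order one or two. The constant $\nu_0$ is not explicit and may lie below the linear stability limit. The scheme inherits its accuracy from the semidiscrete scheme, up to $O(h)$, and we prove no new convergence rate.

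## References

1. P. Baiti, A. Bressan and H. K. Jenssen, An instability of the Godunov scheme, *Comm. Pure Appl. Math.* 59 (2006), 1604–1638.
2. M. J. Berger and P. Colella, Local adaptive mesh refinement for shock hydrodynamics, *J. Comput. Phys.* 82 (1989), 64–84.
3. M. J. Berger and J. Oliger, Adaptive mesh refinement for hyperbolic partial differential equations, *J. Comput. Phys.* 53 (1984), 484–512.
4. S. Bianchini, BV solutions of the semidiscrete upwind scheme, *Arch. Ration. Mech. Anal.* 167 (2003), 1–81.
5. S. Bianchini and A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, *Ann. of Math.* 161 (2005), 223–342.
6. M. Bremer, J. Bachan, C. Chan and C. Dawson, Adaptive total variation stable local timestepping for conservation laws, arXiv:2003.09020.
7. A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford University Press, 2000.
8. A. Bressan, One dimensional hyperbolic conservation laws: past and future, arXiv:2310.16707.
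9. A. Bressan, M. T. Chiri and W. Shen, A posteriori error estimates for numerical solutions to hyperbolic conservation laws, arXiv:2010.00428.
10. A. Bressan and H. K. Jenssen, On the convergence of Godunov scheme for nonlinear hyperbolic systems, *Chinese Ann. Math. Ser. B* 21 (2000), 269–284.
11. L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 35 (1982), 771–831.
12. E. M. Constantinescu and A. Sandu, Multirate timestepping methods for hyperbolic conservation laws, *J. Sci. Comput.* 33 (2007), 239–278.
13. X. Ding, G.-Q. Chen and P. Luo, Convergence of the fractional step Lax–Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics, *Comm. Math. Phys.* 121 (1989), 63–84.
14. J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, *Comm. Pure Appl. Math.* 18 (1965), 697–715.
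15. R. J. LeVeque and B. Temple, Stability of Godunov's method for a class of 2×2 systems of conservation laws, *Trans. Amer. Math. Soc.* 288 (1985), 115–123.
16. S. Osher and R. Sanders, Numerical approximations to nonlinear conservation laws with locally varying time and space grids, *Math. Comp.* 41 (1983), 321–336.
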